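\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{graphicx}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\AG}{\mathcal{A}}
\newcommand{\tO}{\tilde{O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}

\title{Tight Reductions from Triangle Detection to $4$-Cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simple combinatorial algorithms detect a $4$-cycle in an undirected graph in $O(\min\{n^2,m^{4/3}\})$ time. Yuster and Zwick conjectured in the 1990s that the quadratic bound is optimal, but the problem has resisted tight reductions.

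We give a tight reduction from Triangle Detection to $4$-Cycle. It shows that both exponents are optimal for combinatorial algorithms under the Boolean Matrix Multiplication Conjecture. The same construction shows that, under the OMv Conjecture, \emph{every} algorithm needs $n^{2-o(1)}$ time when the edges arrive online.

We also prove a \emph{worst-case to quasirandom-case} self-reduction: if triangles can be detected in truly subquadratic time in graphs of degree $\sqrt n$ that have as few $4$-cycles as a random graph, then the same is true in all graphs of degree $\sqrt n$. Assuming that the latter task is hard, the lower bound for $4$-Cycle against arbitrary algorithms rises from $m^{1.1194}$ to $m^{5/4-o(1)}$. We also get a tight bound for listing $4$-cycles, which was previously known only under hypotheses that have since been refuted.
\end{abstract}

\section{Introduction}

The $4$-Cycle problem asks whether an undirected graph with $n$ vertices and $m$ edges contains a cycle of length four. The classical algorithm for it (see \cite{RL85,YZ97}) has two steps.
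\begin{enumerate}
\item Go over the paths with two edges, and mark the pair of endpoints of each path in a table.
\item Stop as soon as some pair is marked twice, since the two paths form a $4$-cycle.
\end{enumerate}
By the pigeonhole principle this takes $O(n^2)$ time. Treating high-degree vertices separately gives $O(m^{4/3})$ \cite{AYZ97}. Neither exponent has moved in three decades, and Yuster and Zwick \cite{YZ97} conjectured that quadratic time is necessary.

In their paper on worst-case to expander-case reductions, Abboud and Wallheimer \cite{AW23} name three classical problems for which tight bounds have been especially elusive: All-Pairs Max-Flow, Maximum Cardinality Matching, and $4$-Cycle. Since then, almost-linear time algorithms have been found for the first \cite{ALPS23} and announced for the second \cite{OAI26}. For the third, even a super-linear conditional lower bound was open until Abboud, Bringmann, Khoury, and Zamir \cite{ABKZ22} proved $\Omega(m^{1.1194})$. To our knowledge, no tight bound was known under any standard assumption, even for combinatorial algorithms.

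\begin{question}\label{q:1}
Are the classical algorithms for $4$-Cycle optimal?
\end{question}

The natural problem to reduce from is Triangle Detection. It is easy to turn triangles into $4$-cycles, but a worst-case graph is also full of $4$-cycles that have nothing to do with its triangles. Random graphs have far fewer of them, and this leads to a second question. It is known that Triangle Detection stays hard on graphs of constant conductance \cite{AW23,AW24}. However, those reductions add edges and keep all the short cycles of the input. We ask for a notion of pseudo-randomness that excludes them.

\begin{definition}[Quasirandom graph]\label{def:qr}
Let $W(G)$ be the number of closed walks of length $4$ in $G$. An $n$-vertex graph $G$ is \emph{quasirandom} if its maximum degree is at most $\sqrt n$ and $W(G)\le n^2$.
\end{definition}

Since $W(G)$ is the sum of the fourth powers of the eigenvalues, this says that the eigenvalues are at most $n^{1/4}$ in the fourth-moment sense, as in an optimal spectral expander of degree $\sqrt n$. One cannot ask for much more. A graph of average degree $d$ has $W(G)\ge d^4$, so if $W(G)\le n^{2-\eps}$ then the trivial $\tO(m\sqrt n)$ algorithm for Triangle Detection is already subquadratic.

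\begin{question}\label{q:2}
Are quasirandom graphs worst-case instances of Triangle Detection in degree $\sqrt n$?
\end{question}

\subsection{Our Contribution: Two Tight Reductions}

Our main result is a reduction from dense Triangle Detection to $4$-Cycle.

\begin{theorem}[Triangle Detection to $4$-Cycle]\label{thm:main}
There is a deterministic combinatorial algorithm that, given an $n$-vertex graph $G$, constructs in $O(n^{5/2})$ time a list of $O(n)$ bipartite graphs, each with $O(n)$ vertices and $O(n^{3/2})$ edges, such that $G$ contains a triangle if and only if some graph in the list contains a $4$-cycle.
\end{theorem}

Running either classical algorithm on the list takes $O(n^3)$ time, so any polynomial improvement to either one gives a truly subcubic algorithm for Triangle Detection.

Our second result answers Question~\ref{q:2}. It also covers \emph{All-Edges Triangle}, the problem of reporting all edges that lie in a triangle.

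\begin{theorem}[Worst-case to quasirandom-case]\label{thm:qr}
Let $\AG$ be Triangle Detection or All-Edges Triangle. For every $\eps>0$ there is a $\delta>0$ such that, if $\AG$ can be solved in $O(n^{2-\eps})$ time on quasirandom graphs, then it can be solved in randomized $O(n^{2-\delta})$ time on all graphs of maximum degree at most $\sqrt n$.
\end{theorem}

The previous self-reduction of this kind \cite{ABKZ22} leaves about $n^{2.344}$ cycles of length four (see the account in \cite{JX23}).

\subsection{Applications}

Both theorems are unconditional. To derive lower bounds we use the following assumptions, each stated for randomized algorithms and for every constant $\delta>0$.
\begin{itemize}
\item \emph{The BMM Conjecture} \cite{VW18,AV14}. No combinatorial algorithm detects a triangle in $O(n^{3-\delta})$ time. This is equivalent to the same statement for Boolean Matrix Multiplication. As usual, ``combinatorial'' is an informal term that excludes Strassen-like algebraic methods.
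\item \emph{The OMv Conjecture} \cite{HKNS15}. No algorithm computes the Boolean products of an $n\times n$ matrix with $n$ vectors in $O(n^{3-\delta})$ total time, if each product is due before the next vector arrives.
\item \emph{The Sparse Triangle Hypothesis} \cite{AV14,ABKZ22}. No algorithm detects a triangle in graphs of maximum degree at most $\sqrt n$ in $O(n^{2-\delta})$ time.
\end{itemize}
Several central hypotheses of fine-grained complexity were refuted in 2026 \cite{AV26,ALPPW26,CIMY26}. As far as we know, these three remain open. In particular, the triangle algorithm of \cite{AV26} applies to lopsided graphs and not to the balanced ones considered here. Table~\ref{tab} summarizes our bounds.

\begin{table}[h]
\centering
\resizebox{\textwidth}{!}{
\begin{tabular}{|l|c|c|c|c|}
\hline
Problem & Algorithms & Upper Bound & New Lower Bound & Assumption\\ \hline
$4$-Cycle & combinatorial & $n^2$, $m^{4/3}$ & $n^2$, $m^{4/3}$ & BMM\\ \hline
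Girth with additive error $1$ & combinatorial & $n^2$ & $n^2$ & BMM\\ \hline
Incremental $4$-Cycle & all & $n^2$ & $n^2$ & OMv\\ \hline
$4$-Cycle & all & $n^2$, $m^{4/3}$ & $n^{5/3}$, $m^{5/4}$ & Sparse Triangle\\ \hline
Listing all $t$ $4$-cycles & all & $n^2+t$, $m^{4/3}+t$ & $n^2+t$, $m^{4/3}+t$ & Sparse Triangle\\ \hline
\end{tabular}}
\caption{Our lower bounds and the known upper bounds, ignoring $n^{o(1)}$ factors.}
\label{tab}
\end{table}

\paragraph{Combinatorial algorithms.}
Theorem~\ref{thm:main} answers Question~\ref{q:1} for the class of algorithms to which both classical algorithms belong. It also shows that the $O(n^2)$ girth approximation of Itai and Rodeh \cite{IR78} is optimal in this class.

\begin{corollary}\label{cor:bmm}
Under the BMM Conjecture, for every $\eps>0$, no combinatorial algorithm solves $4$-Cycle in $O(n^{2-\eps})$ time or in $O(m^{4/3-\eps})$ time. The same holds for computing a number between $g$ and $g+1$, where $g$ is the girth.
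\end{corollary}

\paragraph{Incremental algorithms.}
In \emph{Incremental $4$-Cycle}, edges are inserted one at a time into an empty graph, and the algorithm must stop exactly when the first $4$-cycle appears. The marking algorithm does this in $O(n^2)$ total time. Here we get a tight bound with no restriction on the algorithm.

\begin{theorem}\label{thm:omv}
Under the OMv Conjecture, for every $\eps>0$, Incremental $4$-Cycle cannot be solved in total time $O(n^{2-\eps})$ or $O(n+m^{4/3-\eps})$.
\end{theorem}

\paragraph{Arbitrary algorithms.}
For the static problem we have two results that apply to all algorithms. The first improves the $\Omega(m^{1.1194})$ bound of \cite{ABKZ22} under the same hypothesis.

\begin{theorem}\label{thm:54}
Under the Sparse Triangle Hypothesis, for every $\eps>0$, $4$-Cycle cannot be solved in $O(m^{5/4-\eps})$ time or in $O(n^{5/3-\eps})$ time.
\end{theorem}

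The second concerns the \emph{$4$-AP} problem: does a given subset of $\{0,\dots,n-1\}$ contain a non-constant arithmetic progression of four terms? It was conjectured to need quadratic time \cite{DFG26}. The conjecture has recently been refuted \cite{ALPPW26}; for example, combining \cite{DFG26} with \cite{CIMY26} gives $O(n^{1.979})$ time. Our reduction preserves the exponent, so it does not depend on that conjecture.

\begin{theorem}\label{thm:ap}
Let $c\ge 3/2$. If $4$-Cycle can be solved in $O(n^{c})$ time or in $O(m^{2c/3})$ time, then $4$-AP can be solved in randomized $O(n^c)$ time.
\end{theorem}

\paragraph{Listing and distance oracles.}
All $t$ $4$-cycles of a graph can be listed in $\tO(\min\{n^2,m^{4/3}\}+t)$ time \cite{AKLS23,JX23}. Matching lower bounds were proved under the 3SUM Hypothesis \cite{ABF23,JX23} and the Exact Triangle Hypothesis \cite{CX24}, both of which are false \cite{AV26}. Theorem~\ref{thm:qr} recovers these bounds.

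\begin{theorem}\label{thm:list}
Suppose that for some $\eps>0$, all $t$ $4$-cycles of a graph can be listed in time $O(n^{2-\eps})+t\cdot n^{o(1)}$ or $O(m^{4/3-\eps})+t\cdot n^{o(1)}$. Then All-Edges Triangle has a truly subquadratic algorithm on graphs of maximum degree at most $\sqrt n$. In particular, the Sparse Triangle Hypothesis is false.
\end{theorem}

Jin and Xu \cite{JX23} derive lower bounds for approximate distance oracles and dynamic shortest paths from the following statement, which they prove under the 3SUM Hypothesis.

\begin{corollary}\label{cor:cycles}
Under the Sparse Triangle Hypothesis, All-Edges Triangle requires $n^{2-o(1)}$ time on graphs of maximum degree at most $\sqrt n$ that have at most $n^{k/2}$ cycles of length $k$, for every $k\ge3$.
\end{corollary}

One case of Question~\ref{q:1} stays open: we do not rule out a subquadratic \emph{algebraic} algorithm for static detection. The instances of Theorem~\ref{thm:main} cannot do so, because fast matrix multiplication solves the problem they encode.

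\subsection{Related Work}

Dahlgaard, Knudsen, and St\"ockel \cite{DKS17} detect $2k$-cycles in $O(m^{2k/(k+1)})$ time and prove a matching combinatorial lower bound for $6$-cycles. Lincoln and Vyas \cite{LV20} extend this to every odd $k$, assuming the hardness of clique detection for combinatorial algorithms. Neither result covers $4$-cycles. Abboud, Akmal, Safier, and Wallheimer \cite{AASW26} prove hardness of Triangle Detection in graphs that exclude a sufficiently dense pattern, by filtering the input through structured graphs.

Our first construction uses the Sidon sets of Erd\H{o}s and Tur\'an \cite{ET41}. Sidon sets are a standard way to control $4$-cycles, both in extremal graph theory (e.g., \cite{TV15}) and in reductions from 3SUM \cite{JX23,KRV26}. The graph we build from them is an abelian, four-layer version of the left-right Cayley complex of \cite{DELLM22}. Cycles whose opposite edges carry equal labels also appear in the hyperclique algorithm of \cite{CIMY26}. The labeling in the proof of Theorem~\ref{thm:ap} resembles the reduction from $4$-AP to Square Detection in \cite{DFG26}.

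Theorem~\ref{thm:qr} continues the \emph{short cycle removal} program of \cite{ABKZ22}. From that paper we take the idea of finding dense pieces between the neighborhoods of adjacent vertices, as well as the random slicing used in Section~\ref{sec:slices}. The optimal cycle counts of \cite{ABF23,JX23,CX24} are obtained by exploiting the numbers in a 3SUM or Exact Triangle instance, and these are not available when the input is just a graph. The principle that many large eigenvalues force a small non-expanding set is due to Arora, Barak, and Steurer \cite{ABS15}. It guided our argument, although we do not use their theorem.

\section{Preliminaries}

We write $[n]=\{0,\dots,n-1\}$, and $(x,y)$, when used as a range, is the set of integers strictly between $x$ and $y$. Graphs are simple and undirected. We keep adjacency lists in balanced search trees, so testing an edge, deleting an edge, and fetching the $i$-th neighbor of a vertex take logarithmic time. The notation $\tO(\cdot)$ hides poly-logarithmic factors.

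Let $N(v)$ be the neighborhood of $v$, and let $\deg_X(v)=|N(v)\cap X|$. For vertex sets $X$ and $Y$, which may intersect, $e(X,Y)$ is the number of \emph{ordered} pairs $(x,y)\in X\times Y$ with $xy\in E$. Classifying closed walks by their first step gives
\begin{equation}\label{eq:W}
W(G)=\sum_{u\in V}\ \sum_{v\in N(u)} e(N(u),N(v)).
\end{equation}
If the maximum degree is $\Delta$, then at most $2n\Delta^2$ closed $4$-walks visit fewer than four distinct vertices.

Randomized algorithms err with probability at most $1/3$. When we call such an algorithm polynomially many times, we tacitly repeat each call logarithmically many times and take the majority (edge by edge, for All-Edges Triangle). All calls are then correct with high probability (w.h.p.).

\begin{fact}[Chernoff bound]
If $X$ is a sum of independent indicators and $\mathbb{E}[X]\le\mu$, then $\Pr[X\ge2\mu]\le e^{-\mu/3}$. Also, $O(\log(1/\xi)/p)$ independent samples distinguish an event of probability at most $p/2$ from an event of probability at least $p$, with error at most $\xi$.
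\end{fact}

\section{Technical Overview}

The usual way to turn a triangle $t,b,c$ into a $4$-cycle is to split $t$ into two adjacent copies. This fails because any two vertices with two common neighbors already form a $4$-cycle. One could first intersect the input with a $4$-cycle-free graph. However, such a graph has only $O(n^{3/2})$ triangles, so a call that costs $n^2$ time would examine far fewer than $n^2$ candidates. For a tight reduction we need a host graph with about $n^2$ cycles of length four, \emph{every one} of which stands for a candidate triangle.

We obtain it by representing $t$ as a \emph{translation} instead of a vertex. The vertices of the host are integers, and the adjacency of $t$ and $b$ is encoded by an edge between $b-t$ and $b$. A triangle $t,b,c$ then becomes the parallelogram $b-t,\ b,\ c,\ c-t$. We restrict $t$ and $c-b$ to two sets of size $\sqrt n$ in which no difference repeats. This leaves about $n\cdot\sqrt n\cdot\sqrt n$ parallelograms and no other $4$-cycles. In particular, the two opposite edges of a $4$-cycle agree on $t$ even though no vertex of the cycle records it.

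Theorem~\ref{thm:qr} needs a different approach. A graph of degree $d$ with many more than $d^4$ closed $4$-walks contains unusually dense pieces $(X,Y)$. We would like to check the edges of such a piece for triangles, at a cost well below $d$ per edge, and delete them. In \cite{ABKZ22} this is done by matrix multiplication, which pays off only for very dense pieces.

Instead, we try to enumerate all paths $x,z,y$ with $x\in X$ and $y\in Y$. If there are too many, then their midpoints $Z$ give two new pieces, $(X,Z)$ and $(Y,Z)$. Both are almost as dense as $(X,Y)$, and one of them is much closer to being a connected component: if $(X,Y)$ contains a $\lambda$ fraction of the edges at its vertices, then the new piece contains about a $\sqrt\lambda$ fraction. So, after a constant number of steps, we either find a piece that is cheap to check or find a piece that is nearly closed. A nearly closed piece that is still dense must be small, and we handle it by recursion. When no dense pieces remain, random sampling splits the graph into quasirandom instances.

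\section{The Reductions}

\subsection{The Parallelogram Construction}

Two finite sets $S,T\subset\mathbb{Z}$ form a \emph{Sidon pair} if the differences $s-s'$ and $t-t'$, taken over all ordered pairs of distinct elements $s,s'\in S$ and $t,t'\in T$, are all different from one another. The property is preserved if we translate $S$ and $T$, even by different amounts. Moreover, all sums $s+t$ are distinct, because $s+t=s'+t'$ implies $s-s'=t'-t$, and then both sides must be zero. Similarly, all the numbers $s-t$ are distinct.

\begin{lemma}[Following \cite{ET41}]\label{lem:sidon}
Let $q=\lceil\sqrt n\rceil$, let $p$ be a prime with $2q<p<4q$, and let $R=2pq$, so that $4n<R<8q^2$. In $O(n)$ time we can compute $p$ and a Sidon pair $S,T\subseteq[R]$ with $|S|=|T|=q$, such that the translates $S+\sigma$ with $\sigma\in(-p,2p)$ cover $[R]$, and so do the translates $T+\tau$ with $\tau\in(-p,2p)$.
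\end{lemma}

\begin{proof}
The prime exists by Bertrand's postulate, and it is odd. For $x\in[p]$, let $f(x)=2px+(x^2\bmod p)$. Suppose that $f(x)-f(x')=f(y)-f(y')$ and $x\ne x'$. The four residues contribute less than $2p$ in absolute value to this equation. Hence $x-x'=y-y'$, and $x^2-x'^2\equiv y^2-y'^2\pmod p$. Dividing by $x-x'$ gives $x+x'\equiv y+y'\pmod p$. It follows that $2x\equiv 2y\pmod p$, so $x=y$ and $x'=y'$.

Therefore $S=\{f(i): i\in[q]\}$ and $T=\{f(q+i)-2pq: i\in[q]\}$ form a Sidon pair. The $i$-th element of either set lies in $2pi+[p]$. Given $z\in[R]$, let $i=\lfloor z/(2p)\rfloor$. Then $z$ minus the $i$-th element lies in $(-p,2p)$.
\end{proof}

\begin{definition}[Parallelogram graph]
A \emph{parallelogram graph} over a Sidon pair $(S,T)$ has four disjoint layers $A,B,C,D$, each a copy of a finite set of integers. We write $x_A$ for the copy of $x$ in $A$, and so on. Every edge has one of the forms
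\[
\{x_A,(x+t)_B\},\qquad \{x_B,(x+s)_C\},\qquad \{x_A,(x+s)_D\},\qquad \{x_D,(x+t)_C\},
\]
where $s\in S$ and $t\in T$. Any subset of these edges is allowed.
\end{definition}

\begin{lemma}\label{lem:par}
A parallelogram graph is bipartite, and each of its $4$-cycles has the form
\[
a_A,\quad (a+t)_B,\quad (a+s+t)_C,\quad (a+s)_D\qquad\text{for some } a\in\mathbb{Z},\ s\in S,\ t\in T .
\]
\end{lemma}

\begin{proof}
The two sides are $A\cup C$ and $B\cup D$. A $4$-cycle thus consists of two vertices of $A\cup C$ and two of their common neighbors.

Consider distinct vertices $x_A$ and $y_A$. A common neighbor $x+t=y+t'$ in $B$ gives a representation $x-y=t'-t$, and a common neighbor $x+s=y+s'$ in $D$ gives a representation $x-y=s'-s$. The representation determines the neighbor, and a Sidon pair allows at most one representation in total. So $x_A$ and $y_A$ have at most one common neighbor. The same argument, with the signs reversed, applies to $x_C$ and $y_C$.

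Hence a $4$-cycle passes through some $a_A$ and some $c_C$. Each of their common neighbors is $(a+t)_B$ or $(a+s)_D$ for a pair $(s,t)$ with $s+t=c-a$. There is at most one such pair, and the lemma follows.
\end{proof}

In the next three subsections, $q,p,R,S,T$ are as in Lemma~\ref{lem:sidon}.

\subsection{From Triangle Detection to $4$-Cycle}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify $V(G)$ with $[n]$. For every $\sigma,\tau\in(-p,2p)$ we build a parallelogram graph $H_{\sigma,\tau}$ over $(S+\sigma,T+\tau)$. The layers $B$ and $C$ are copies of $[n]$, and the layers $A$ and $D$ are copies of $(-n,n)$.
\begin{enumerate}
\item For every $t\in(T+\tau)\cap[n]$ and every neighbor $x$ of $t$ in $G$, add the edges $\{(x-t)_A,x_B\}$ and $\{(x-t)_D,x_C\}$.
\item For every $s\in S+\sigma$ and every $b$ with $\{b,b+s\}\in E(G)$, add the edge $\{b_B,(b+s)_C\}$.
\item For every $s\in S+\sigma$ and every $a$ with $a,a+s\in(-n,n)$, add the edge $\{a_A,(a+s)_D\}$.
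\end{enumerate}
There are fewer than $9p^2=O(n)$ graphs. Each has fewer than $6n$ vertices and at most $5nq$ edges, and can be built from the adjacency matrix of $G$ in $O(nq)$ time.

Suppose that $H_{\sigma,\tau}$ has a $4$-cycle. Let $a,s,t$ be as in Lemma~\ref{lem:par}, and put $b=a+t$ and $c=a+s+t$. The cycle uses the edges $\{(b-t)_A,b_B\}$ and $\{(c-t)_D,c_C\}$, so $t$ is adjacent in $G$ to both $b$ and $c$. It also uses $\{b_B,c_C\}$, so $b$ is adjacent to $c$. Thus $G$ has a triangle.

Conversely, let $t,b,c$ be a triangle of $G$ with $b<c$, and let $s=c-b$. Since $s,t\in[R]$, there are $\sigma,\tau\in(-p,2p)$ with $s\in S+\sigma$ and $t\in T+\tau$. Then $(b-t)_A,\,b_B,\,c_C,\,(c-t)_D$ is a $4$-cycle of $H_{\sigma,\tau}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bmm}]
On each graph in the list, either running time is $O(n^{2-\eps})$. We would therefore detect triangles combinatorially in $\tO(n^{3-\eps}+n^{5/2})$ time. The graphs are bipartite, so their girth is either $4$ or at least $6$, and a number between $g$ and $g+1$ tells these cases apart.
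\end{proof}

\subsection{From OMv to Incremental $4$-Cycle}

\begin{proof}[Proof of Theorem~\ref{thm:omv}]
Suppose that such an algorithm exists, and assume w.l.o.g.\ that $\eps\le1/2$. On $O(n)$ vertices and $O(n^{3/2})$ insertions it takes $O(n^{2-\eps})$ time. A \emph{query} to a Boolean matrix specifies a set $X$ of rows and a set $Y$ of columns, and asks whether the submatrix $X\times Y$ contains a $1$.

\begin{claim}
An online sequence of $Q$ queries to an $n\times n$ matrix $M$, of which $Q^+$ have a positive answer, can be answered in $\tO\big((Q+\sqrt n\,(Q^++1))\cdot n^{2-\eps}\big)$ time.
\end{claim}

\begin{proof}
Index the rows by $[n]$ and the columns by $n+[n]$, so that $c-b\in[R]$ for every row $b$ and column $c$. Write $T=\{t_0,\dots,t_{q-1}\}$. We work in phases. At the start of a phase we create, for every $\sigma\in(-p,2p)$, a new incremental instance $H_\sigma$. It is a parallelogram graph over $(S+\sigma,T)$ whose layers are copies of $(-R,R)$. For every $s\in S+\sigma$, we insert all possible edges $\{a_A,(a+s)_D\}$, and the edges $\{b_B,(b+s)_C\}$ with $M[b,b+s]=1$.

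On the $i$-th query $(X_i,Y_i)$ of the phase, we insert into every $H_\sigma$ the edges $\{(b-t_i)_A,b_B\}$ for $b\in X_i$ and $\{(c-t_i)_D,c_C\}$ for $c\in Y_i$. We answer positively as soon as some instance reports a $4$-cycle, and negatively if none does. The phase ends after a positive answer or after $q$ queries.

By Lemma~\ref{lem:par}, a $4$-cycle in $H_\sigma$ is the same as an index $j\le i$ together with an entry $M[b,c]=1$ such that $b\in X_j$, $c\in Y_j$, and $c-b\in S+\sigma$. The earlier queries of the phase were negative, and the translates of $S$ cover $[R]$. Hence a $4$-cycle appears in some $H_\sigma$ exactly when the current query is positive. There are at most $Q/q+Q^++1$ phases, and each takes $\tO(q\cdot n^{2-\eps})$ time.
\end{proof}

Now take an OMv instance of dimension $N$. Cut the matrix into $n\times n$ blocks, where $n=\lceil N^{1/3}\rceil$, padding it with zeros if needed. When a vector $v$ arrives, we go over the blocks and make one query to each. The set $X$ consists of the rows of the block whose output entry is not yet known to be $1$, and $Y$ consists of the columns of the block in the support of $v$. After a positive answer we multiply the block by $v$ directly, in $O(n^2)$ time. This reveals a new $1$ in the output, so there are at most $N^2$ positive answers overall. (This charging argument is standard \cite{VW18,HKNS15}.) The total time is
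\[
\tO\big((N/n)^2\cdot N\cdot n^{2-\eps}+N^2\cdot n^{5/2}\big)=\tO\big(N^{3-\eps/3}+N^{17/6}\big),
\]
contradicting the OMv Conjecture. As long as all answers are correct, the insertions are determined by the OMv input. The argument therefore also applies to randomized algorithms that work against an oblivious adversary.
\end{proof}

\subsection{From Arithmetic Progressions to $4$-Cycle}

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
Given $X\subseteq[n]$, put each element independently and uniformly into one of four classes $X_0,\dots,X_3$. Pick $\sigma\in(-R,2R)$ uniformly. Build a parallelogram graph over $(S+\sigma,T)$ whose layers are copies of $[5R]$. For $s\in S+\sigma$ and $t\in T$, and whenever both endpoints exist, it contains the edge
\[
\begin{array}{llll}
\{x_B,(x+s)_C\} & \text{if } x-2s\in X_0,\qquad & \{x_A,(x+s)_D\} & \text{if } x-s\in X_1,\\[2pt]
\{x_A,(x+t)_B\} & \text{if } x-t\in X_2, & \{x_D,(x+t)_C\} & \text{if } x-2t\in X_3.
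\end{array}
\]
The graph has $O(n)$ vertices and is built in $O(n^{3/2})$ time. By Lemma~\ref{lem:par}, a $4$-cycle gives $a,s,t$ with
\[
a+t-2s\in X_0,\qquad a-s\in X_1,\qquad a-t\in X_2,\qquad a+s-2t\in X_3 .
\]
These four numbers form a progression with difference $s-t$. It is not constant, since the classes are disjoint.

Conversely, let $x_0<x_1<x_2<x_3$ be a progression in $X$ with difference $h$. With probability $4^{-4}$ we have $x_i\in X_i$ for all $i$. The $q^2$ numbers $h+t-s_0$, for $s_0\in S$ and $t\in T$, are distinct and lie in $(-R,2R)$. So, independently, $\sigma$ is one of them with probability at least $q^2/(3R)\ge1/24$. In that case $s=s_0+\sigma$ equals $t+h$. Put $a=x_2+t$. The numbers $a$, $a+t$, $a+s$, and $a+s+t$ all lie in $[5R]$, and they form a $4$-cycle. A constant number of repetitions completes the proof.
\end{proof}

\subsection{The Worst-Case to Quasirandom-Case Reduction}\label{sec:qr}

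In this subsection we assume that $\AG$ can be solved in $O(n^{2-\eps})$ time on quasirandom graphs, where w.l.o.g.\ $\eps\le0.05$, and we set $\kappa=\eps/10$. An instance consists of an integer $d$ and a graph with $n\le d^2$ vertices and maximum degree at most $d$. Both $\tO(\cdot)$ and ``w.h.p.'' refer to $d$. We may assume that $d$ exceeds any given constant, since otherwise the instance has constant size. If $n\le d^{1.1}$, then Strassen's algorithm \cite{Str69} solves $\AG$ in time
\begin{equation}\label{eq:base}
O(n^{2.81})=O(n\cdot d^{1.991})=O(nd^{2-\kappa}).
\end{equation}
We begin with graphs that have few closed $4$-walks.

\begin{lemma}\label{lem:few}
Instances with $W(G)\le d^{4+\kappa}$ can be solved w.h.p.\ in $\tO(nd^{2-\kappa})$ time.
\end{lemma}

\begin{proof}
By \eqref{eq:base} we may assume that $r:=n/d\ge d^{0.1}$. Let $g=\lceil d^2/n\rceil$, so that $n/g\le r^2$ and $d/g\le r$, and let $N=\lceil100\,d^{\kappa/2}r^2\rceil$. We run $O(\log d)$ independent rounds and take the union of their answers.

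In a round, each vertex gets a uniformly random color from $[g]$. By the Chernoff bound, with probability $1-o(1)$ each color has at most $2r^2$ vertices and each vertex has at most $2r$ neighbors of each color. If this fails, we skip the round. For every triple $I\in[g]^3$, let $G_I$ be the subgraph induced by the colors in $I$. It has at most $6r^2$ vertices and maximum degree at most $6r\le\sqrt N$. We pad it with isolated vertices so that it has $N$ vertices.

Next, we test whether $G_I$ is quasirandom. A random vertex and three random neighbor indices from $[\lfloor\sqrt N\rfloor]$ describe the first three steps of a closed $4$-walk with probability $W(G_I)/(N\lfloor\sqrt N\rfloor^3)$. So $\tO(\sqrt N)$ samples give a test that w.h.p.\ accepts if $W(G_I)\le N^2/2$ and rejects if $W(G_I)>N^2$. We run the assumed algorithm on the accepted graphs.

For correctness, fix a triangle of $G$ and let $I$ be its triple of colors. If the round is not skipped, then at most $2\cdot6r^2(6r)^2=432r^4$ closed $4$-walks of $G_I$ visit fewer than four vertices, and at most $12(6r)^3\le2592r^4$ visit a vertex of the triangle. Every other closed $4$-walk of $G$ lies in $G_I$ with probability at most $(3/g)^4$, so the expected number of these in $G_I$ is at most $81d^\kappa r^4$. By Markov's inequality, with probability at least $3/4-o(1)$ the round is not skipped and
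\[
W(G_I)\le(432+2592+324)\,d^\kappa r^4\le N^2/2 .
\]
Hence, w.h.p., every triangle lies in an accepted graph in some round.

After sorting the edges by their colors, each $G_I$ is built and tested in $\tO(N^{3/2})$ time. Since $g^3r^4=O(nd^2)$ and $N^{\eps}\ge r^{2\eps}\ge d^{2\kappa}$, the total time is $\tO(nd+g^3N^{2-\eps})=\tO(nd^{2-\kappa})$.
\end{proof}

We now explain how to reach this case. A \emph{piece} is a pair $P=(X,Y)$ of vertex sets with $e(P):=e(X,Y)>0$. Its edges are the edges $xy$ with $x\in X$ and $y\in Y$, and there are at least $e(P)/2$ of them. Define
\[
\rho(P)=\frac{e(P)}{|X||Y|},\qquad
\mu(P)=\frac{e(P)}{\max\{|X|,|Y|\}},\qquad
\lambda(P)=\frac{e(P)}{d\sqrt{|X||Y|}} .
\]
These measure its density, its average degree, and how close it is to being a $d$-regular component. Fix a parameter $L\ge1$ and let $\ell=\log_2(2d)$. We say that $P$ is \emph{closed} if $\lambda(P)\ge L^{-2}$, and that it is \emph{cheap} if
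\[
\sum_{z\in V}\deg_X(z)\deg_Y(z)\le4\ell^2\cdot\frac{d\,e(P)}{L}.
\]
By \emph{scanning} $P$ we mean reading the adjacency lists of $X\cup Y$ to compute all nonempty sets $N(z)\cap X$ and $N(z)\cap Y$. This takes $\tO(d\,e(P)/\mu(P))$ time and tells us whether $P$ is cheap or closed.

\begin{lemma}[Growing a piece]\label{lem:grow}
If $P$ is not cheap, then within the time of a scan we can find a piece $P'$ with
\[
e(P')\ge\frac{e(P)}L,\qquad \rho(P')\ge\frac{\rho(P)}L,\qquad \mu(P')\ge\frac{\mu(P)}L,\qquad \lambda(P')\ge\sqrt{\frac{\lambda(P)}L}.
\]
\end{lemma}

\begin{proof}
Write $e=e(P)$. Group the vertices $z$ that have neighbors in both $X$ and $Y$ according to the powers of two $k_X,k_Y\le d$ with $k_X\le\deg_X(z)<2k_X$ and $k_Y\le\deg_Y(z)<2k_Y$. There are at most $\ell^2$ groups, and each vertex contributes less than $4k_Xk_Y$ to the sum above. Since $P$ is not cheap, some group $Z$ satisfies
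\begin{equation}\label{eq:Z}
k_Xk_Y|Z|\ge de/L .
\end{equation}
We have $k_Y\le d$ and $k_Y|Z|\le e(Y,Z)\le d|Y|$. Substituting each of these into \eqref{eq:Z} gives
\[
k_X|Z|\ge \frac eL\qquad\text{and}\qquad k_X\ge \frac{e}{L|Y|}.
\]
Since $e(X,Z)\ge k_X|Z|$, we get
\[
e(X,Z)\ge\frac eL,\qquad
\rho(X,Z)\ge\frac{k_X}{|X|}\ge\frac{\rho(P)}L,\qquad
\mu(X,Z)\ge\min\Big\{\frac{e}{L|X|},\,k_X\Big\}\ge\frac{\mu(P)}L .
\]
By symmetry, the same three bounds hold for $(Y,Z)$. Finally, by \eqref{eq:Z},
\[
\lambda(X,Z)\cdot\lambda(Y,Z)\ge\frac{k_Xk_Y|Z|^2}{d^2|Z|\sqrt{|X||Y|}}\ge\frac{\lambda(P)}L .
\]
Let $P'$ be whichever of $(X,Z)$ and $(Y,Z)$ has the larger value of $\lambda$.
\end{proof}

\begin{lemma}[Checking a piece]\label{lem:check}
Let $P$ be cheap or closed. After a scan and $\tO(d\,e(P)/L)$ further time, we can output a list of triangles and a vertex set $U$, such that every triangle containing an edge of $P$ is in the list or in the induced subgraph $G[U]$, and
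\[
|U|\le 3L^5\cdot\min\Big\{\frac{L^4e(P)}d,\ \frac d{\rho(P)}\Big\}.
\]
\end{lemma}

\begin{proof}
To \emph{process} a vertex $z$, we test all pairs in $(N(z)\cap X)\times(N(z)\cap Y)$ for adjacency and list the triangles found. If $P$ is cheap, we process every vertex met in the scan and return $U=\emptyset$.

Suppose that $P$ is closed. Let $e=e(P)$ and $h=\max\{|X|,|Y|\}$. Since $e\le d\min\{|X|,|Y|\}$, we have $L^{-4}\le\lambda(P)^2\le e/(dh)$ and $\rho(P)\le d/h$. That is,
\[
h\le\min\{L^4e/d,\ d/\rho(P)\}.
\]
Let $Z=\{z:\deg_X(z)>d/L^5\}$. As $\sum_z\deg_X(z)\le dh$, we have $|Z|\le L^5h$. We return $U=X\cup Y\cup Z$, which has at most $3L^5h$ vertices, and we process the vertices met in the scan that are not in $Z$. The number of pairs tested is at most
\[
\frac d{L^5}\sum_z\deg_Y(z)\le\frac{d^2h}{L^5}\le\frac{de}L .
\]
A triangle $x,y,z$ with $x\in X$ and $y\in Y$ is listed if $z\notin Z$, and lies in $G[U]$ otherwise.
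\end{proof}

Call an exponent $\beta\in[1.1,2]$ \emph{good} if, for some $\delta\in(0,1]$, all instances with $n\le d^\beta$ can be solved in randomized $\tO(nd^{2-\delta})$ time.

\begin{lemma}\label{lem:step}
If $\beta$ is good, then so is $\min\{2,\beta+\kappa/2\}$.
\end{lemma}

\begin{proof}
Let $\delta$ be the constant for $\beta$. Choose a constant $\eta>0$ so small that, with $J=\lceil\log_2(1/\eta)\rceil$, we have $10\eta\le\delta$ and $(2J+6)\eta\le\kappa/2$. Set $L=d^\eta$ and $K=d^\kappa$. For large $d$,
\begin{equation}\label{eq:par}
L\ge6,\qquad L^{10}\le d^\delta,\qquad L^{2J+6}\le\sqrt K .
\end{equation}
It suffices to handle instances with $d^\beta<n\le\min\{d^2,d^\beta\sqrt K\}$. Let $\theta=Kd^3/(2n)$. The algorithm performs $\lceil10n/L\rceil$ \emph{trials}, each working on the graph left by the previous ones.
\begin{enumerate}
\item Pick $u\in V$ and $i\in[d]$ uniformly. If $u$ has no $i$-th neighbor, end the trial. Otherwise, let $v$ be this neighbor and let $P_0=(N(u),N(v))$. Compute $e(P_0)$, and end the trial if $e(P_0)<\theta$.
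\item Apply Lemma~\ref{lem:grow} repeatedly to get $P_1,P_2,\dots$, stopping at the first piece $P$ in the sequence $P_0,P_1,\dots$ that is cheap or closed.
\item Apply Lemma~\ref{lem:check} to $P$, and solve $\AG$ on $G[U]$ with the algorithm for $\beta$.
\item Delete the edges of $P$.
\end{enumerate}
After the last trial we run the algorithm of Lemma~\ref{lem:few} on the remaining graph, stopping it if it exceeds its time bound. We output the union of all answers, including the listed triangles.

\begin{claim}\label{cl:trial}
In a trial that reaches Step 2, we have $e(P)\ge e(P_0)/L^J$ and $|U|\le d^\beta$, and Steps 2--4 take $\tO(d\,e(P)/L)$ time.
\end{claim}

\begin{proof}
Both sides of $P_0$ have at most $d$ vertices, and $n\le d^2$. Hence
\[
\rho(P_0)\ge\frac\theta{d^2}=\frac{Kd}{2n},\qquad \mu(P_0)\ge\frac\theta d\ge\frac K2,\qquad \lambda(P_0)\ge\frac\theta{d^2}\ge\frac1d .
\]
By Lemma~\ref{lem:grow} and induction, $\lambda(P_j)\ge d^{-2^{-j}}/L$. Since $2^{-J}\le\eta$, the piece $P_J$ is closed if the sequence gets that far. So Step 2 applies the lemma at most $J$ times, and every $P_j$ in the sequence satisfies
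\[
e(P_j)\le L^Je(P),\qquad \mu(P_j)\ge\frac K{2L^J},\qquad \rho(P_j)\ge\frac{Kd}{2nL^J}.
\]
Each scan therefore takes $\tO(d\,e(P)L^{2J}/K)$ time, which is $\tO(d\,e(P)/L)$ by \eqref{eq:par}. The second bound of Lemma~\ref{lem:check} gives
\[
|U|\le\frac{3L^5d}{\rho(P)}\le\frac{6L^{J+5}n}K\le\frac n{\sqrt K}\le d^\beta ,
\]
so the algorithm for $\beta$ applies to $G[U]$. By the first bound of that lemma, building and solving this instance takes $\tO(|U|d^{2-\delta})=\tO(L^9e(P)d^{1-\delta})=\tO(d\,e(P)/L)$ time. Step 4 takes $\tO(e(P))$ time.
\end{proof}

Step 4 deletes at least $e(P)/2$ edges, and the input has at most $nd/2$ edges. Thus the values $e(P)$ sum to at most $nd$, and Steps 2--4 take $\tO(nd^2/L)$ time over all trials. Step 1 takes $\tO(d^2)$ time per trial, which gives the same total. Together with Lemma~\ref{lem:few}, the running time is $\tO(nd^{2-\eta})$.

\begin{claim}
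With probability at least $0.9$, the remaining graph has $W(G)\le Kd^4$.
\end{claim}

\begin{proof}
Call a trial \emph{active} if $W(G)>Kd^4$ when it starts. Condition on any history that leads to an active trial, and let $e(P_0)=0$ if $u$ has no $i$-th neighbor. By \eqref{eq:W}, $\mathbb{E}[e(P_0)]=W(G)/(nd)>2\theta$. Outcomes with $e(P_0)<\theta$ contribute at most $\theta$ to this expectation. So, by Claim~\ref{cl:trial}, the trial deletes at least $\theta/(2L^J)$ edges in expectation. At most $nd/2$ edges are ever deleted, and therefore the expected number of active trials is at most
\[
\frac{ndL^J}\theta=\frac{2n^2L^J}{Kd^2}\le\frac{2nL^J}K\le\frac nL .
\]
Deletions never increase $W(G)$, so the claim can fail only if all $\lceil10n/L\rceil$ trials are active. By Markov's inequality this has probability at most $0.1$.
\end{proof}

It remains to check correctness. Every subroutine runs on a subgraph of the input, so everything it reports comes from a triangle of the input. Conversely, consider a triangle of the input. If none of its edges is deleted, it is handled by Lemma~\ref{lem:few}. Otherwise, it is still intact in Step 3 of the first trial that deletes one of its edges, and by Lemma~\ref{lem:check} it is listed or lies in $G[U]$. The output is thus correct with probability at least $0.9-o(1)$.
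\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qr}]
The exponent $1.1$ is good by \eqref{eq:base}. Applying Lemma~\ref{lem:step} $\lceil1.8/\kappa\rceil$ times shows that $2$ is good. Take $d=\lceil\sqrt n\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
By Theorem~\ref{thm:qr}, it suffices to reduce from Triangle Detection on a quasirandom graph $G$. All eigenvalues of $G$ have absolute value at most $\sqrt n$. So for $k\ge4$, the number of closed $k$-walks is at most $n^{(k-4)/2}W(G)\le n^{k/2}$. For $k=3$, we sample a vertex and two neighbor indices $\tO(\sqrt n)$ times. If $G$ has more than $n^{3/2}$ triangles, this finds one w.h.p. If none is found, we run the algorithm for the restricted class on $G$.
\end{proof}

\subsection{From Quasirandom Graphs to $4$-Cycle Detection and Listing}\label{sec:slices}

Let $G$ be a quasirandom graph on $n$ vertices. Color each vertex uniformly at random from $[g]$, where $g\ge3$, and let $V_i$ be the set of vertices of color $i$. For $i<j<k$, the \emph{slice} $H_{ijk}$ has four layers $V_i,V_j,V_k,V_i'$, where $V_i'=\{u':u\in V_i\}$ is a new copy of $V_i$. It contains the edges of $G$ between $V_i$ and $V_j$ and between $V_j$ and $V_k$. It also contains an edge $wu'$ for every edge $wu$ of $G$ with $w\in V_k$ and $u\in V_i$, and an edge $uu'$ for every $u\in V_i$. A $4$-cycle of the slice is \emph{true} if it uses an edge $uu'$, and \emph{false} otherwise.

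\begin{lemma}\label{lem:slice}
The true $4$-cycles of $H_{ijk}$ are in bijection with the triangles of $G$ colored $i,j,k$. Replacing each $u'$ by $u$ maps the false $4$-cycles of $H_{ijk}$ injectively to $4$-cycles of $G[V_i\cup V_j\cup V_k]$ in which two opposite vertices have the same color.
\end{lemma}

\begin{proof}
In a $4$-cycle through $uu'$, the other neighbor of $u$ is some $v\in V_j$, and the other neighbor of $u'$ is some $w\in V_k$. This cycle exists exactly when $u,v,w$ is a triangle.

A false cycle traces a closed $4$-walk on the path of layers $V_i,V_j,V_k,V_i'$. Such a walk has two opposite positions in the same layer. It cannot visit both ends of the path, so the four vertices remain distinct in $G$. The map is injective because each edge of $G$ has at most one copy in the slice.
\end{proof}

Let $F$ be the number of pairs consisting of a $4$-cycle of $G$ and a triple $i<j<k$ that contains all its colors. By Lemma~\ref{lem:slice}, the slices have at most $F$ false cycles in total. A fixed $4$-cycle has all its colors in a fixed triple with probability $(3/g)^4$, so
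\begin{equation}\label{eq:F}
\mathbb{E}[F]\le g^3\cdot(3/g)^4\cdot W(G)\le81n^2/g .
\end{equation}
A fixed triangle gets three distinct colors with probability at least $1-3/g$. In the two proofs below we bound the expected running time, which suffices by Markov's inequality.

\begin{proof}[Proof of Theorem~\ref{thm:list}]
By Theorem~\ref{thm:qr}, it suffices to solve All-Edges Triangle on a quasirandom graph $G$. Assume w.l.o.g.\ that $\eps\le1/2$, and let $g=\lceil n^{\eps/4}\rceil$. Since $\sum_{uv\in E}|N(u)\cap N(v)|^2\le W(G)\le n^2$ and $|E|\le n^{3/2}$, the Cauchy--Schwarz inequality shows that $G$ has at most $n^{7/4}$ triangles.

We list the $4$-cycles of every slice and keep the true ones. Each slice has $O(n)$ vertices and $O(n^{3/2})$ edges, and each triangle appears in at most one slice. By \eqref{eq:F}, the expected time is
\[
\tO(g^3n^{2-\eps})+(n^{7/4}+n^2/g)\cdot n^{o(1)}=n^{2-\eps/4+o(1)} .
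\]
After $O(\log n)$ independent colorings, all triangles have been listed w.h.p.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:54}]
Suppose that such an algorithm exists, where w.l.o.g.\ $\eps\le1/4$. By Theorem~\ref{thm:qr}, it suffices to detect a triangle in a quasirandom graph $G$ in truly subquadratic time. Let $\gamma=\eps/8$ and $g=\lceil n^{1/4+\gamma}\rceil$. By the Chernoff bound, w.h.p.\ each color has at most $2n/g$ vertices and each vertex has at most $2\sqrt n/g$ neighbors of each color; otherwise we give up. Every slice then has $O(n^{3/4})$ vertices and $O(n)$ edges. We build all slices in $\tO(g^3n)$ time and proceed as follows.
\begin{enumerate}
\item Enumerate the two-edge paths of $G$ whose endpoints have the same color. There are at most $2n^2/g$ of them. By sorting them by their endpoints, list all $4$-cycles of $G$ in which two opposite vertices have the same color. Each such cycle has at most three colors, so there are at most $F$ of them, and each is listed at most twice.
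\item For each listed cycle and each triple $i<j<k$ that contains its colors, test whether it is the image of a false cycle of $H_{ijk}$. This takes $\tO(F)$ time, and by Lemma~\ref{lem:slice} it finds all false cycles of all slices.
\item For each false cycle of a slice $H_{ijk}$, pick one of its edges. Check whether the corresponding edge of $G$ lies in a triangle colored $i,j,k$, by going over the neighbors of one endpoint that have the third color. If so, answer ``yes''. Otherwise, delete the edge from $H_{ijk}$. This takes $\tO(F\sqrt n/g)$ time in total.
\item Run the $4$-Cycle algorithm on every slice, and answer ``yes'' if it finds a cycle. Under either assumed bound, a call takes $O(n^{5/4-3\eps/4})$ time.
\end{enumerate}
Step 3 destroys every false cycle and no true cycle. Hence we answer ``yes'' exactly when $G$ has a triangle with three distinct colors, which is the correct answer with probability $1-o(1)$. By \eqref{eq:F}, the expected running time is
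\[
\tO\Big(\frac{n^2}g+\frac{n^{5/2}}{g^2}+g^3n^{5/4-3\eps/4}\Big)
=\tO\big(n^{7/4}+n^{2-2\gamma}+n^{2-3\gamma}\big)=\tO(n^{2-\eps/4}).\qedhere
\]
\end{proof}

\end{document}
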